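\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\liq}{\mathcal{L}}
\newcommand{\cok}{\operatorname{cok}}

\title{Almost all alternating sign matrices are invertible}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Zeilberger counted alternating sign matrices by their top row, Stroganov by their top and bottom rows, and Karklinsky and Romik by their top two rows. We prove a structure theorem for the enumeration by the top $k$ rows, valid for every $k\le n/2$, and use it to study the determinant of a uniformly random $n\times n$ alternating sign matrix. We show that the matrix is singular with probability $(1+o(1))\sqrt{8/(3\pi n)}$, and that in almost every singular one the first row equals the last row or the first column equals the last column. We also show that the cokernel follows the Cohen--Lenstra distribution in the limit. For example, the proportion of alternating sign matrices with odd determinant tends to $0.2887\ldots$
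\end{abstract}

\section{Introduction}

A square matrix with entries $0,\pm1$ is an \textbf{alternating sign matrix (ASM)} if, along each row and each column, the partial sums are $0$ or $1$ and the total is $1$. If $M$ is an ASM of order $n$, the sum of its first $i$ rows is the indicator vector $\one_{\lambda^i}$ of a set $\lambda^i=\{\lambda^i_1<\dots<\lambda^i_i\}$. These sets satisfy $\lambda^{i+1}_a\le\lambda^i_a\le\lambda^{i+1}_{a+1}$, that is, they are the rows of a \textbf{monotone triangle}. We define $\mu^i$ in the same way from the last $i$ rows, so that $\mu^i$ is the complement of $\lambda^{n-i}$ in $[n]=\{1,\dots,n\}$.

Write $\alpha(S)$ for the number of monotone triangles with bottom row $S$, and put
$$A_n=\alpha([n]),\qquad A_{n,S}=\alpha([n]\setminus S)\quad(S\subseteq[n]).$$
Thus $A_n$ counts all ASMs of order $n$, and the \textbf{multiply-refined enumeration number} $A_{n,S}$ counts those with any prescribed top $|S|$ rows adding up to $\one_S$. Zeilberger \cite{zeil} proved that $A_{n,k}=A_{n,\{k\}}$ satisfies
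\begin{equation}\label{eq:refined}
\frac{A_{n,k}}{A_n}=\binom{n+k-2}{n-1}\binom{2n-k-1}{n-1}\Big/\binom{3n-2}{n-1}.
\end{equation}
The case $|S|=2$ was taken up by Fischer and Romik \cite{fr} and solved by Karklinsky and Romik \cite{kr}, using a formula of Stroganov \cite{stroganov}.

One purpose of such formulas is to describe a typical ASM. Much is now known about its geometry: a fixed number of top rows \cite{gorin}, the arctic curve and its fluctuations \cite{aggarwal,liao}, and the limit shape \cite{bo}. These results do not describe how an ASM behaves as a matrix. Singular ASMs have been studied algebraically \cite{oq}, but we know of no proof that even a positive proportion of ASMs are invertible. The difficulty is that a few exceptional rows, at any depth, could create a linear relation without affecting the limit shape.

From now on $M$ is a uniformly random ASM of order $n$. Our main result is the following.

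\begin{thm}\label{thm:main}
There is a constant $\kappa>0$ such that
$$\PP(\det M=0)=\sqrt{\frac{8}{3\pi n}}+O(n^{-1/2-\kappa}).$$
The probability that $M$ is singular although its first and last rows differ, and its first and last columns differ, is $O(n^{-1/2-\kappa})$.
\end{thm}

For matrices with independent entries, invertibility with high probability goes back to Koml\'os \cite{komlos}, and the sharp asymptotics were obtained only recently \cite{hsw}. For those matrices the group $\cok M=\ZZ^n/M\ZZ^n$ has a universal limiting law \cite{wood}. ASMs obey the same law, despite their frozen corners and the dependence among their entries.

\begin{thm}\label{thm:cl}
Let $P$ be a finite set of primes, and let $\Gamma_p$ be a finite abelian $p$-group for each $p\in P$. Then
$$\lim_{n\to\infty}\PP\big(\cok M\otimes\ZZ_p\cong\Gamma_p\text{ for all }p\in P\big)=\prod_{p\in P}\frac{1}{|\mathrm{Aut}\,\Gamma_p|}\prod_{i\ge1}(1-p^{-i}).$$
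In particular, $\det M$ is odd with limiting probability $\prod_{i\ge1}(1-2^{-i})$.
\end{thm}

We do not obtain a closed formula for $A_{n,S}$. Its place is taken by the next theorem, which gives control of every row.

\begin{thm}\label{thm:rows}
Let $1\le k\le n/2$.

(a) There is a random set $\mathcal P$ of $k$ disjoint pairs in $[n]$ such that
$$\sum_{|S|=k}\alpha(S)A_{n,S}\prod_{s\in S}z_s=A_n\,\mathbb E\prod_{\{a,b\}\in\mathcal P}\frac{z_a+z_b}{2}.$$
Equivalently, $\lambda^k$ can be sampled by choosing one element of each pair of $\mathcal P$, uniformly and independently.

(b) There is an absolute constant $c>0$ such that row $k$ of $M$ has at least $ck$ nonzero entries with probability $1-O(e^{-ck})$, uniformly in $n$.
\end{thm}

Part (a) is proved by folding the \textbf{square ice} configuration of $M$ along its $k$th row and exchanging paths between the two layers. Exchanges between two superimposed configurations are classical (see \cite{sheffield}), as is the decomposition of ice configurations into trails (see \cite{cll}). Part (b) supplies many local moves in each row. We use these as a source of independent bits, as Cook \cite{cook} used switchings for regular digraphs. The final stages adapt standard arguments for matrices with independent entries \cite{komlos,kks}, including counting modulo a prime \cite{fjls}. We also use Fischer's operator formula, Stroganov's formula, and theorems of Gorin, Klartag--Lehec, Bufetov--Obukhov and Friedman--Washington. Each is stated where it is needed.

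Our exponent $\kappa$ is very small. We expect the following stronger statement, which we have not proved.

\begin{conj}
For every $a>0$ there is a $d$ such that, outside an event of probability $O(n^{-a})$, the matrix $M$ is singular only if its $2d$ outermost rows or its $2d$ outermost columns are linearly dependent.
\end{conj}

Throughout, $c$ denotes a positive constant that may change from line to line, and $e_1,\dots,e_n$ is the standard basis. The \textbf{depth} of a row or column index $i$ is $\min(i,n-i)$. We use freely that the law of $M$ is invariant under the symmetries of the square.

\section{Square ice and the multiply-refined enumeration}

\begin{proof}[Proof of Theorem \ref{thm:rows}(a)]
Consider the two $k\times n$ arrays $B_{t,j}=M_{k+1-t,j}$ and $B'_{t,j}=M_{k+t,j}$, drawn on the same grid. We call the side of the grid adjacent to $t=1$ the fold. For each array, give every edge a state in $\{0,1\}$. A horizontal edge carries the sum of the entries to its left. A vertical edge carries the sum of all entries of that column of $M$ lying beyond it, as seen from the fold. At every vertex these states satisfy the ice rule
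$$\text{left}+\text{near}=\text{right}+\text{far}.$$
On the $n$ edges at the fold, the states are $\one_{\lambda^k}$ for $B$ and $\one-\one_{\lambda^k}$ for $B'$. On the far side, $B$ has all states $0$. On the left and right sides the two arrays have the same states.

Keep only the edges where the two states differ. Direct such an edge to the right, or away from the fold, if its state in $B$ is $1$, and in the opposite direction otherwise. Every vertex then has equal in-degree and out-degree. The fold edges in $\lambda^k$ enter the grid, and the only edges that leave it are the other fold edges.

At each vertex of degree $4$, choose uniformly one of the two ways to pair incoming with outgoing edges. This splits the edges into directed trails. Exactly $k$ trails have both ends at the fold, and each joins an element of $\lambda^k$ to an element of its complement. Let $\mathcal P$ be the set of their pairs of endpoints.

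Take one of these trails and exchange the states of $B$ and $B'$ along it. The ice rule is preserved, the states at the fold remain complementary, and no other boundary state changes. So the result is again an ASM. The undirected edge set is the same, and the pairings still match incoming with outgoing edges. The operation is therefore a measure-preserving involution on ASMs equipped with pairings. It fixes $\mathcal P$ and replaces one element of $\lambda^k$ by its partner. The $k$ involutions commute, and along each orbit $\lambda^k$ runs through all $2^k$ choices.
\end{proof}

A \textbf{block} of a set of integers is a maximal interval contained in it. Given $\mathcal P$, the set $\lambda^k$ is determined by the first and last elements of its blocks, and these lie in a known set of size $2k$. Hence
\begin{equation}\label{eq:blocks}
\PP(\lambda^k\text{ has at most }k/50\text{ blocks})\le2^{-k}(100e)^{k/25}\le e^{-ck}.
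\end{equation}

A \textbf{hop} replaces an element $s$ of a set by $s+1$ or $s-1$, provided that this number is not already in the set.

\begin{lem}\label{lem:hop}
If $|S|=k$ and $S'$ arises from $S$ by hops on pairwise disjoint pairs of integers, then $\alpha(S)\le e^{2k}\alpha(S')$.
\end{lem}

\begin{proof}
Let $E_a$ be the shift $x_a\mapsto x_a+1$ and let $V_{ab}=1+E_aE_b-E_a$. Fischer \cite{fischer} proved that for integers $x_1<\dots<x_k$,
$$\alpha(x_1,\dots,x_k)=\prod_{a<b}V_{ab}\prod_{a<b}\frac{x_b-x_a}{b-a}.$$
We use this to regard $\alpha$ as a polynomial. The operator $\sum_a(E_a+E_a^{-1}-2)$ is symmetric and lowers degrees. It therefore annihilates the Vandermonde product, and hence $\alpha$. Also $V_{a+1,a}\alpha$ is antisymmetric in $x_a,x_{a+1}$, which gives
$$\alpha(\dots,x,x,\dots)+\alpha(\dots,x+1,x+1,\dots)=\alpha(\dots,x,x+1,\dots).$$
So in the identity $\sum_a(E_a+E_a^{-1})\alpha=2k\alpha$, evaluated at a $k$-set $T$, the terms that are not hops have a nonnegative total. Thus the values of $\alpha$ at the hops of $T$ add up to at most $2k\alpha(T)$.

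Now undo the $N$ hops leading to $S'$ one at a time. When $m$ of them remain, undoing a suitable one multiplies $\alpha$ by at most $2k/m$. The total factor is at most $(2k)^N/N!\le e^{2k}$.
\end{proof}

\begin{lem}\label{lem:strip}
There is an absolute constant $h$ such that for $h<k\le n/2$, rows $k-h+1,\dots,k$ of $M$ contain at least $k/200$ nonzero entries in total, with probability $1-O(e^{-ck})$.
\end{lem}

\begin{proof}
Take $h\ge1000$. Call these $h$ rows the strip, and call rows $k-h+1,\dots,n$ the lower part. A lower part determines $R=\lambda^{k-h}$ and has probability $\alpha(R)/A_n$. Call it bad if the strip has fewer than $k/200$ nonzero entries and $\lambda^k$ has more than $k/50$ blocks. By \eqref{eq:blocks} it is enough to bound the probability of a bad lower part.

In a bad lower part, at least $k/100-2$ blocks $[s,s']$ of $\lambda^k$ satisfy $1<s\le s'<n$ and have the strip equal to zero in columns $s-1,\dots,s'+1$. Select $N=\lfloor k/250\rfloor$ of them for which these column ranges are disjoint. On each range, $R$ agrees with $\lambda^k$, and each row of the strip has a constant partial sum.

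For each selected block choose one row of the strip. If its partial sum on the range is $0$, insert $+1,-1$ in columns $s',s'+1$, and let $s'$ hop to the right in $R$. If it is $1$, insert $-1,+1$ in columns $s-1,s$, and let $s$ hop to the left in $R$. This gives $h^N$ distinct valid lower parts. By Lemma \ref{lem:hop}, each has at least $e^{-2k}$ times the probability of the original one.

The original is recovered by erasing some of the at most $k$ nonzero entries of the new strip. So a bad lower part occurs with probability at most $2^ke^{2k}h^{-N}$, which is at most $e^{-k}$ for large $h$.
\end{proof}

Define the \textbf{corner sums} and the \textbf{height function} by
$$C(i,j)=\sum_{a\le i,\ b\le j}M_{a,b},\qquad H(i,j)=i+j-2C(i,j)\qquad(0\le i,j\le n).$$
Then $H$ is uniform among the functions that have the prescribed boundary values and change by $\pm1$ between neighbours. A \textbf{site} is a point of $[n-1]^2$. It is \textbf{flippable} if $H$ takes the same value at its four neighbours. Given all other values, $C$ has two consecutive possible values at a flippable site, and one at any other site.

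Let $N_i$ be the number of nonzero entries in row $i$ of $M$, and let $F_i$ be the number of flippable sites $(i,j)$. We claim that
\begin{equation}\label{eq:flip}
F_i\ge N_i/2\qquad(1\le i<n).
\end{equation}
Call a site a peak if it is higher than both of its vertical neighbours, and a valley if it is lower than both. Note that $M_{i,j}\ne0$ exactly when $H(i,\cdot)-H(i-1,\cdot)$ changes sign between $j-1$ and $j$. In that case one of $(i,j-1)$, $(i,j)$ is a peak or a valley, since otherwise $M_{i+1,j}=M_{i,j}$. Moreover, they are not both peaks or both valleys. So row $i$ has at least $N_i/2$ maximal runs of peaks or of valleys.

If $(i,j)$ is a peak and its neighbour $(i,j')$ is not, then for one of $i'=i\pm1$ we have
$$H(i,j')=H(i',j')-1\le H(i',j)=H(i,j)-1.$$
Hence a highest site of a maximal run of peaks is flippable. Valleys are treated in the same way, and \eqref{eq:flip} follows.

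\begin{proof}[Proof of Theorem \ref{thm:rows}(b)]
If $N_i\ge m$, then by \eqref{eq:flip} there are at least $m/4$ flippable sites $(i,j)$ with $j$ of one parity. Fix a parity and condition on $H$ off the sites of row $i$ with that parity. Each flippable one among them then gives $M_{i+1,j}\ne0$ with probability $1/2$, independently. Therefore
$$\PP(N_i\ge m,\ N_{i+1}<m/16)\le2e^{-cm}.$$
We may assume $k>h$. Lemma \ref{lem:strip} provides a row $i\in(k-h,k]$ with $N_i\ge k/(200h)$, and we apply the last inequality at most $h$ times.
\end{proof}

Adjacent flippable sites cannot be resampled independently, so we thin them out. Attach fair bits to the points of $\ZZ^2$, independent of each other and of $M$. Let $\Lambda$ be the set of sites $x$ whose bit is $1$ while the bits at $x+(1,0)$ and $x+(0,1)$ are $0$. No two sites of $\Lambda$ are adjacent. Sites at mutual $\ell^\infty$ distance at least $2$ belong to $\Lambda$ independently, each with probability $1/8$.

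A \textbf{coin} is a flippable site of $\Lambda$. Let $\mathcal F$ be the $\sigma$-field generated by $\Lambda$ and the values of $H$ off $\Lambda$. The set of coins is $\mathcal F$-measurable. Given $\mathcal F$, the array $C$ is a fixed array plus an independent fair bit at each coin. By Theorem \ref{thm:rows}(b), \eqref{eq:flip} and symmetry, there is an absolute constant $c_0\in(0,1)$ such that
\begin{equation}\label{eq:coins}
\PP(\text{a given row or column of depth $k$ has fewer than $c_0k$ coins})=O(e^{-ck}).
\end{equation}

\section{Coins in the liquid region}

For $0\le x\le1/2$ let $g(x)=\frac12\big(1+x-\sqrt{3x(2-x)}\big)$. This function decreases from $1/2$ to $0$. The \textbf{liquid region} is
$$\liq=\big\{(x,y)\in(0,1)^2:\ \min(y,1-y)>g(\min(x,1-x))\big\}.$$
Put $U=\liq\cap(0,1/2)^2$. Consider functions on $\ZZ^2$, modulo constants, whose increments in both coordinate directions lie in $\{0,1\}$. For $q\in[0,1]^2$, let $\sigma(q)$ be the supremum of the specific entropies of translation-invariant measures on such functions with mean slope $q$.

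The following is contained in Theorems 1.1, 2.6 and 5.6 of \cite{bo}. Part (b) rests on work of Lammers and Tassy \cite{lt}.

\begin{thm}[Bufetov--Obukhov \cite{bo}]\label{thm:bo}
There is a Lipschitz function $\varphi$ on $[0,1]^2$ with the following properties.

(a) For each $\epsilon>0$, $\PP\big(\max_{i,j}|C(i,j)/n-\varphi(i/n,j/n)|>\epsilon\big)=O(e^{-cn^2})$, with constants depending on $\epsilon$.

(b) $n^{-2}\log A_n\to\int\sigma(\nabla\varphi)$. The function $\sigma$ is continuous and concave on $[0,1]^2$, and strictly concave on $(0,1)^2$.

(c) $\varphi(1-x,y)=y-\varphi(x,y)$ and $\varphi(x,1-y)=x-\varphi(x,y)$.

(d) On $U$, $\varphi(x,y)$ is the value of a function of two auxiliary variables, jointly real-analytic in these and in $(x,y)$, at its unique stationary point. This point is nondegenerate.
\end{thm}

By (d) and the implicit function theorem, $\varphi$ is real-analytic on the connected set $U$. By (c), $\varphi(x,1/2)=x/2$ and $\varphi(1/2,y)=y/2$, so neither partial derivative is identically $0$ or $1$ on $U$. Consequently
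\begin{equation}\label{eq:interior}
\nabla\varphi\in(0,1)^2\text{ almost everywhere on }\liq,\qquad\varphi>0\text{ on }U.
\end{equation}

Call a site $x$ \textbf{$L$-good} if it can be made flippable by changing $H$ only at sites at $\ell^\infty$ distance less than $L$ from $x$.

\begin{lem}\label{lem:good}
For each $\epsilon>0$ there is an $L$ such that, for all large $n$, with probability at least $1-1/n$ all but $\epsilon n^2$ sites of $n\liq$ are $L$-good.
\end{lem}

\begin{proof}
Otherwise there are $n=n_L\to\infty$ for which the complementary event $E_L$ has probability greater than $1/n$. Condition on $E_L$ and pick a uniform site $X$. Along a subsequence, the joint law of $X/n$ and $C(X+\cdot)-C(X)$ converges weakly to a measure $du\,\nu_u$. For almost every $u\in[0,1]^2$, the measure $\nu_u$ is translation invariant. Its mean slope is $\nabla\varphi(u)$, because Theorem \ref{thm:bo}(a) survives the conditioning. Since being $L$-good is a local property and is monotone in $L$,
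\begin{equation}\label{eq:notgood}
\int_\liq\nu_u(\text{the origin is not $L$-good})\,du\ge\epsilon\qquad\text{for every }L.
\end{equation}

Fix $\ell$. The increments of $C$ in the squares of a tiling by squares of side $\ell$, together with $O(\ell n)$ further bits, determine $M$. Apply subadditivity of entropy and average over the $\ell^2$ tilings. Group the squares according to a dyadic partition of $[0,1]^2$, use concavity of entropy, and let $n\to\infty$. The conditioned $M$ has entropy at least $\log(A_n/n)$, so
$$\int\sigma(\nabla\varphi)\le\sum_Q|Q|\,\ell^{-2}\,\mathrm{Ent}_\ell(\nu_Q).$$
Here $\nu_Q$ is the average of $\nu_u$ over the dyadic cell $Q$, and $\mathrm{Ent}_\ell$ is the entropy of the increments in one square. Refining the partition and then letting $\ell\to\infty$, we find that the specific entropy of $\nu_u$ has integral at least $\int\sigma(\nabla\varphi)$. It therefore equals $\sigma(\nabla\varphi(u))$ for almost every $u$.

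Specific entropy is the average of its values on the ergodic components. By strict concavity and \eqref{eq:interior}, for almost every $u\in\liq$, almost all components of $\nu_u$ have slope $\nabla\varphi(u)\in(0,1)^2$. The increments are bounded, so the ergodic theorem shows that $\nu_u$-almost surely $C(y)-C(0)=\nabla\varphi(u)\cdot y+o(|y|)$.

For large $L$ we thus have $|H(y)-H(0)|\le|y|_1-2$ whenever $|y|_\infty=L$. Keep these values and $H(0)$, and assign $H(0)+1$ to the four neighbours of the origin. These data are $1$-Lipschitz and have the right parities, so they extend to a height function on the square. Hence the origin is almost surely $L$-good for large $L$, contradicting \eqref{eq:notgood}.
\end{proof}

\begin{lem}\label{lem:rect}
For each $\epsilon>0$ there is a $c_\epsilon>0$ such that the following holds with probability $1-O(1/n)$. Whenever $|B|,|B'|\ge\epsilon n$ and $B\times B'$ is a set of sites in $n\liq$, this set contains at least $c_\epsilon n^2$ coins.
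\end{lem}

\begin{proof}
Apply Lemma \ref{lem:good} with $\epsilon^2/2$. On the resulting event, each such $B\times B'$ contains at least $\epsilon^2n^2/(8L^2)$ $L$-good sites from some residue class modulo $(2L\ZZ)^2$.

Fix $B$, $B'$ and a class. Condition on $H$ at all sites at $\ell^\infty$ distance at least $L$ from every point of the class. This determines which sites of the class are $L$-good. The squares around these sites are conditionally independent and have at most $2^{4L^2}$ fillings each. So each $L$-good site is a coin with probability at least $2^{-4L^2}/8$, independently. Chernoff's inequality gives a failure probability $e^{-cn^2}$, and there are at most $4^n\cdot4L^2$ choices of $B$, $B'$ and the class.
\end{proof}

\section{The outermost rows and evaluation of the main term}

Near the boundary, \eqref{eq:coins} is too weak, and we use instead that the entries of $\lambda^k$ fluctuate on the scale $\sqrt n$. First, replacing $\lambda^1_1,\dots,\lambda^{k-1}_1$ by $\lambda^k_1$ gives another monotone triangle, and this map is at most $\binom{n+k}{k}$-to-one. With \eqref{eq:refined} this yields
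\begin{equation}\label{eq:tail}
\PP(\lambda^k_1\le n/2-t)\le\binom{n+k}{k}\PP(\lambda^1_1\le n/2-t)=\binom{n+k}{k}O(e^{-ct^2/n}).
\end{equation}

We need two further known results. Gorin \cite{gorin} proved that for fixed $k$ the vector $\sqrt{8/(3n)}\,(\lambda^k_a-n/2)_{a\le k}$ converges in law to the ordered spectrum of a $k\times k$ GUE matrix. Klartag and Lehec \cite{kl} proved that if nonnegative functions on $\ZZ^d$ satisfy
$$f_1(x)f_2(y)\le f_3\big(\lfloor\tfrac{x+y}2\rfloor\big)f_4\big(\lceil\tfrac{x+y}2\rceil\big)\quad\text{for all }x,y,$$
then $\sum f_1\sum f_2\le\sum f_3\sum f_4$. We call this the \textbf{midpoint inequality}. It applies to monotone triangles with a given bottom row, since these are closed under both rounded midpoints.

Put $K=\lceil\log^2n\rceil$.

\begin{lem}\label{lem:outer}
Let $2\le k\le K$ and $t\ge1$. The probability that every entry of $\lambda^k$ is at distance less than $t$ from an entry of $\lambda^1,\dots,\lambda^{k-1},\mu^1,\dots,\mu^K$ is $O(t^2n^{-1}\log^{18}n)$.
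\end{lem}

\begin{proof}
Let $m=2K+1$, $z=\lfloor n/2\rfloor$ and $s=\lfloor\sqrt n\rfloor$, and consider the event
$$E=\{\lambda^m_2\le z-2s,\ \lambda^m_{m-1}\ge z+2s\}.$$
The variable $T=\min\{i:C(i,z-2s)\ge2\}$ is an entry of the monotone triangle of the transpose of $M$. By the midpoint inequality its law is log-concave, so $\PP(T>4j)\le\PP(T>4)^j$. By Gorin's theorem, $\PP(T>4)$ is bounded away from $1$. Together with symmetry, this gives $\PP(E^c)=O(n^{-3})$.

Condition on $\beta=(\mu^1,\dots,\mu^K)$. After discarding values of $\beta$ of total probability $O(n^{-3})$, we may assume $\PP(E\mid\beta)\ge2/3$. Then one of $E\cap\{\lambda^m_{K+1}\ge z\}$ and $E\cap\{\lambda^m_{K+1}\le z\}$ has conditional probability at least $1/3$. We treat the first case using the two smallest entries of $\lambda^k$. The second is its mirror image and uses the two largest. There is a value $S=\{s_1<\dots<s_m\}$ of $\lambda^m$, with $s_2\le z-2s$ and $s_{K+1}\ge z$, such that every triangle with bottom row $S$ has conditional probability at least $n^{-m^2}/3$.

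For integers $x\in[z-2s,z-s)$ and $y\in[z-s,z)$ set
$$\lambda^k=(x,y,s_{m-k+3},\dots,s_m),\qquad\lambda^{k-1}=(z-s,s_{m-k+3},\dots,s_m),$$
and complete the rows above in a way that does not depend on $x,y$. Since $s_a\le\lambda^k_a\le s_{a+m-k}$, the rows $k<i<m$ can be filled in by $\lambda^i_a=\max(s_a,\lambda^k_{a-i+k})$, where terms with a nonpositive index are omitted.

Now fix two places in the arrays $\lambda^1,\dots,\lambda^{k-1},\beta$. Let $\zeta_1,\zeta_2$ be the entries there, and let $Y=(\lambda^k_1-\zeta_1,\lambda^k_2-\zeta_2)$. Put $q(v)=\PP(Y=v\mid\beta)$. The construction shows that $q(v)\ge n^{-m^2}/3$ on an $s\times s$ square of lattice points.

For $u\in\mathbb R^2$ let $Q(u)=\PP(|Y-u|_\infty\le1\mid\beta)$. Rounding a midpoint changes each coordinate of $Y$ by at most $1/2$. So for any $v_0\in\ZZ^2$ the midpoint inequality gives
$$Q(u)\,q(v_0)\le Q\big(\tfrac{u+v_0}{2}\big)^2.$$
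Choose the least $j$ with $2^j\ge\log(3n^{m^2})$, so that $2^j=O(\log^5n)$. Iterating $j$ times, we obtain for every $v$ in the square
$$Q\big(v_0+2^{-j}(v-v_0)\big)\ge q(v)^{2^{-j}}q(v_0)^{1-2^{-j}}\ge q(v_0)/e.$$
As $v$ runs through a grid of spacing $3\cdot2^j$, the events on the left are disjoint. Hence $q(v_0)=O(n^{-1}\log^{10}n)$. It remains to sum over $O(K^4)$ pairs of places and $O(t^2)$ values of $v_0$.
\end{proof}

Let $\mathcal R$ be the event that the first and last rows of $M$ are equal, and let $\mathcal R'$ be the corresponding event for columns.

\begin{lem}\label{lem:mainterm}
$\PP(\mathcal R\cup\mathcal R')=\sqrt{8/(3\pi n)}+O(n^{-2/3}\log^{18}n)$.
\end{lem}

\begin{proof}
Let $B_{n,i,i}$ count the ASMs with a $1$ at both $(1,i)$ and $(n,i)$. The diagonal case of Stroganov's formula \cite{stroganov} (see also \cite{kr}) reads
$$B_{n,i,i}=\frac{2}{A_{n-1}}\sum_{k<i}A_{n-1,k}(A_{n,k+1}-A_{n,k}).$$
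The summand changes sign under $k\mapsto n-k$. Summing over $i$, and taking $A_{n,k+1}/A_{n,k}$ from \eqref{eq:refined}, we get
$$\PP(\mathcal R)=\sum_{k=1}^{n-1}\frac{A_{n-1,k}}{A_{n-1}}\,\frac{A_{n,k}}{A_n}\,\frac{(n-1)(n-2k)^2}{k(2n-k-1)}.$$
Write $k=n/2+u\sqrt n$. The terms with $|u|>\log n$ are negligible. For the others, Stirling's formula shows that each of the first two factors is
$$\frac{2}{\sqrt{3\pi n}}\,e^{-4u^2/3}\Big(1+O\big((1+|u|^3)/\sqrt n\big)\Big).$$
Therefore
$$\PP(\mathcal R')=\PP(\mathcal R)=\frac{64}{9\pi\sqrt n}\int_{\mathbb R}u^2e^{-8u^2/3}\,du+O(1/n)=\sqrt{\frac2{3\pi n}}+O(1/n).$$

Given $\lambda^2,\dots,\lambda^n$, the entry $\lambda^1_1$ is uniform on $[\lambda^2_1,\lambda^2_2]$. If $1<\lambda^2_1$ and $\lambda^2_2<n$, its value does not affect $\mathcal R'$. By \eqref{eq:tail} and Lemma \ref{lem:outer} with $t=n^{1/6}$,
$$\PP(\mathcal R\cap\mathcal R')\le\PP(\mathcal R')/t+\PP(\lambda^2_2-\lambda^2_1<t)+O(e^{-cn})=O(n^{-2/3}\log^{18}n).\qedhere$$
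\end{proof}

\section{Exclusion of short relations}

We now regard $C=(C(i,j))_{i,j\in[n]}$ as a matrix. It is obtained from $M$ by unimodular row and column operations, so it has the same determinant and an isomorphic cokernel.

Let $\eta\in(0,1/2)$ be a small constant, to be fixed in the next lemma. Call an index \textbf{deep} if its depth is at least $\eta n/4$. Fix an integer $r\ge0$, and let $J$ be a uniformly random set of $r$ deep indices, independent of $M$ and $\Lambda$. Only $r=0$ is needed for Theorem \ref{thm:main}. For a prime $p$, a \textbf{relation} is a nonzero vector $w\in\FF_p^n$ orthogonal to all columns of $C$ with index outside $J$. Taking differences of consecutive columns, we see that a relation satisfies
\begin{equation}\label{eq:rel}
\sum_iw_i\one_{\lambda^i}\in W_J:=\mathrm{span}\{e_j-e_{j+1}:j\in J\}.
\end{equation}

\begin{lem}\label{lem:short}
If $\eta$ is a sufficiently small absolute constant, then the probability that $\mathcal R$ fails and some relation has fewer than $\eta n$ nonzero coordinates is at most $n^{-1+o(1)}$, uniformly in $p$.
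\end{lem}

\begin{proof}
We first choose constants. Take $\Theta$ with $2^{10}\Theta^{-c_0/2}\le1/2$. Take $\delta_1\in(0,1/2)$ with $g(\delta_1)<1/2-(\Theta+1)\delta_1$, and let $m=\lfloor\delta_1n\rfloor$. By Theorem \ref{thm:bo}(a) and \eqref{eq:interior}, we have $\lambda^m_1\le(1/2-(\Theta+1)\delta_1)n$ with probability $1-O(e^{-cn})$. By \eqref{eq:tail}, there is a $\delta\in(0,\delta_1)$ such that $\lambda^{\lfloor\delta n\rfloor}_1\ge(1/2-\delta_1)n$ with probability $1-O(e^{-cn})$. So outside an event of probability $O(e^{-cn})$,
\begin{equation}\label{eq:room}
\lambda^i_1-\lambda^m_1\ge\Theta m\quad\text{and}\quad\mu^i_1-\mu^m_1\ge\Theta m\qquad(1\le i\le\delta n).
\end{equation}

We shall use an observation of Odlyzko \cite{odlyzko}: an affine subspace of dimension $d$ contains at most $2^d$ zero-one vectors, because some $d$ coordinates determine the rest. The bit at a coin $(k,j)$ changes $\one_{\lambda^k}$ by $e_j-e_{j+1}$ and changes no other $\lambda^i$. Suppose that row $k$ has $N$ coins, and let $V^*$ be the span of their $N$ independent directions. Condition on everything except the bits at these coins. Then any subspace $W$ determined by the conditioning contains $\one_{\lambda^k}$ with conditional probability at most
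\begin{equation}\label{eq:odl}
2^{\dim(W\cap V^*)-N}.
\end{equation}

Let $k$ be the largest depth in the support of a short relation. Since $\one_{\lambda^{n-i}}=\one-\one_{\mu^i}$, the arguments below are symmetric between top and bottom. So for $k\ge1$ we may assume $w_k\ne0$.

\medskip\noindent\emph{Case 1: $k>\delta n$.} By \eqref{eq:rel}, $\one_{\lambda^k}$ lies in the span of $W_J$ and fewer than $\eta n$ of the other vectors $\one_{\lambda^i}$. By \eqref{eq:coins} and \eqref{eq:odl}, this happens for some such $k$ with probability at most
$$O(ne^{-c\delta n})+n\sum_{s\le\eta n}\binom ns\,2^{\eta n+r-c_0\delta n}.$$
This is exponentially small if $\eta$ is small enough. We fix such an $\eta$.

\medskip\noindent\emph{Case 2: $K<k\le\delta n$.} Here $\one_{\lambda^k}$ lies in the span $W$ of $W_J$, $\one$ and the vectors
\begin{equation}\label{eq:list}
\one_{\lambda^1},\dots,\one_{\lambda^{k-1}},\one_{\mu^1},\dots,\one_{\mu^k}.
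\end{equation}
The dimension of $W$ may exceed the number of coins, so we must show that $W\cap V^*$ is small.

Condition on $\lambda^m,\dots,\lambda^{n-m}$ and on all entries of $\lambda^i$ and $\mu^i$, $i<m$, except the smallest ones. Let $V_0$ be the span of the vectors $e_x-e_{x+1}$ and $e_{x-1}-e_x$, where defined, for $x\in\lambda^k\setminus\{\lambda^k_1\}$. All but at most two of the directions spanning $V^*$ lie in $V_0$. Adjoin the vectors \eqref{eq:list} to $V_0$ in order, and let $f$ be the number of steps at which the dimension does not increase. Then
$$\dim(W\cap V^*)\le\dim(W\cap V_0)+2\le f+r+3.$$
The space $V$ reached at the end has dimension at most $4k$.

Under the conditioning, the numbers $x_i=\lambda^i_1$ form a uniformly random weakly decreasing sequence with $x_m$ given, subject only to an upper bound on each term. The sequence $(\mu^i_1)$ is independent of it and of the same kind. Reveal $x_1,x_2,\dots$ in turn. To reveal $x_i$, ask whether $x_i=x$ for $x=x_{i-1},x_{i-1}-1,\dots$, where $x_0=n$.

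When this question is asked, $(x_i,\dots,x_{m-1})$ is uniform on a down-set in the distributive lattice of weakly decreasing sequences with values in $[x_m,x]$. The event $x_i=x$ is increasing. By the FKG inequality, its conditional probability is at most its probability in the whole lattice, which is
$$\frac{m-i}{x-x_m+m-i}.$$
Call a question \emph{dangerous} if $x-x_m\ge\Theta m$ and a positive answer would put $\one_{\lambda^i}$ in the current span. A dangerous question is answered positively with conditional probability at most $1/\Theta$.

If $x$ and $x'$ are consecutive dangerous questions for the same $i$, then $e_x-e_{x'}\in V$. Over all $i$, the intervals between such $x$ and $x'$ have disjoint interiors, so these vectors are linearly independent. Hence there are at most $k+\dim V\le5k$ dangerous questions. We then treat $(\mu^i_1)$ in the same way, which adds at most $5k$ more.

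On the event \eqref{eq:room}, each step counted by $f$ comes from a positive answer to a dangerous question. So the probability that \eqref{eq:room} holds and $f\ge c_0k/2$ is at most $2^{10k}\Theta^{-c_0k/2}\le2^{-k}$. Thus $\dim(W\cap V^*)\le c_0k/2+r+3$ with probability $1-O(e^{-ck})$. Neither $W$ nor $V^*$ depends on the bits at the coins of row $k$. By \eqref{eq:coins} and \eqref{eq:odl}, $\PP(\one_{\lambda^k}\in W)=O(e^{-ck})$. The sum over $k>K$ is $O(1/n)$.

\medskip\noindent\emph{Case 3: $k\le K$.} Except with probability $O(rK^2/n)$, none of the sets $\lambda^i,\mu^i$ with $i\le K$ meets $J\cup(J+1)$. Write the left side of \eqref{eq:rel} as a combination of $\one$ and the vectors $\one_{\lambda^i},\one_{\mu^i}$ with $1\le i\le k$. Looking at a coordinate outside all these sets and outside $J\cup(J+1)$, we see that the coefficient of $\one$ vanishes. This rules out $k=0$. It also shows that each entry of $\lambda^k$ occurs in one of $\lambda^1,\dots,\lambda^{k-1},\mu^1,\dots,\mu^k$. For $k=1$ this is the event $\mathcal R$. For $2\le k\le K$ we apply Lemma \ref{lem:outer} with $t=1$.
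\end{proof}

\section{Exclusion of structured relations}

Put $c_1=c_0\eta/4$. By \eqref{eq:coins}, with probability $1-O(e^{-cn})$ every deep column has at least $c_1n$ coins. The quantity $1-2g(x)=\sqrt{3x(2-x)}-x$ exceeds $2x$ for $0<x<1/2$ and equals $1$ at $x=1/2$. Hence
$$\gamma:=\min_{\eta/4\le x\le1/2}\big(1-2g(x)-\min(2x,1-c_1)\big)\in(0,1).$$
Set $\kappa=\gamma/32$ and $\tau=n^{-1/2+\kappa}$. Let $\epsilon>0$ be a constant that is sufficiently small in terms of $\gamma$, $\eta$ and $c_1$. Write $\|\cdot\|$ for the distance to the nearest integer. Call $w\in\FF_p^n$ \textbf{spread} if every deep column $j$ has at least $\epsilon n$ coins $(i,j)$ with $\|w_i/p\|>\tau$. The set of spread vectors is $\mathcal F$-measurable.

\begin{lem}\label{lem:long}
Uniformly over primes $p\le2n^{1/2+\kappa}$, with probability $1-O(1/n)$ every relation with at least $\eta n$ nonzero coordinates is spread.
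\end{lem}

\begin{proof}
Condition on $\mathcal F$ and $J$. We may assume that each deep column has at least $c_1n$ coins and that the conclusion of Lemma \ref{lem:rect} holds. We take a union bound over the vectors $w$ that are not spread and have at least $\eta n$ nonzero coordinates.

Let $b=\lceil\epsilon n\rceil$. Let $B$ consist of the $b$ deepest indices in the support of $w$, with ties broken in a fixed way, and let $xn$ be the smallest depth in $B$. The rest of the support lies among the at most $2xn+1$ indices of depth at most $xn$. In particular $x\ge\eta/4$.

For a given $x$, the number of vectors $w$ is therefore at most $\binom nbp^{2xn+b+1}$. Since $w$ is not spread, this number is also at most
$$n\binom nbp^{(1-c_1)n+b}\,(2\lfloor\tau p\rfloor+1)^n.$$
Indeed, choose a deep column where the condition fails, and among the rows of its coins choose $b$ that include all those with $\|w_i/p\|>\tau$. For large $n$ we have $2\lfloor\tau p\rfloor+1\le p^{5\kappa}$: the left side is $1$ if $p<1/\tau$, and is at most $6n^{2\kappa}$ otherwise. Since $\epsilon$ is small and $p\ge2$, the number of vectors is at most
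\begin{equation}\label{eq:count}
p^{(\min(2x,1-c_1)+6\kappa)n}.
\end{equation}

Now fix $w$. Each column $j$ of depth greater than $g(x)n$ satisfies $B\times\{j\}\subset n\liq$. By Lemma \ref{lem:rect}, all but $\epsilon n$ of these columns have at least $c_\epsilon n$ coins in the rows of $B$. Consider such a column, and let $I$ be the set of rows of $B$ in which it has a coin. Fourier inversion, H\"older's inequality and the bound $|\cos\pi t|\le e^{-2\|t\|^2}$ show that it is orthogonal to $w$ with probability at most
$$\frac1p\sum_{\xi\in\FF_p}\prod_{i\in I}\Big|\cos\frac{\pi\xi w_i}p\Big|\le\frac1p\sum_{\xi\in\FF_p}\Big|\cos\frac{\pi\xi}p\Big|^{|I|}\le\frac1p+\frac2{\sqrt{c_\epsilon n}}\le p^{-1+3\kappa}.$$
The last inequality holds for large $n$, as one checks separately for $p\le n^{1/4}$, for $n^{1/4}<p\le n^{1/2}$, and for $n^{1/2}<p\le2n^{1/2+\kappa}$.

The columns are conditionally independent, and at least $(1-2g(x)-\epsilon)n-r-1$ of the columns just considered lie outside $J$. So $w$ is a relation with probability at most $p^{-(1-2g(x)-4\kappa)n}$. The product of this with \eqref{eq:count} is at most $p^{-(\gamma-10\kappa)n}\le2^{-\gamma n/2}$, and there are at most $n$ values of $x$.
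\end{proof}

\section{Completion of the proof}

We first show that for each fixed $D\ge1$, uniformly over primes $p\le2n^{1/2+\kappa}$,
\begin{equation}\label{eq:corank}
\PP\big(\text{$\mathcal R$ and $\mathcal R'$ fail, and $C$ has corank at least $D$ over $\FF_p$}\big)\le\frac{3}{\eta}\,p^{-D}+n^{-1+o(1)}.
\end{equation}

For a deep index $j$, let $Z_j\subseteq\FF_p^n$ be the space of vectors orthogonal to all columns of $C$ other than the $j$th. Let $E_j$ be the event that $\dim Z_j\ge D$, that every nonzero vector of $Z_j$ is spread, and that column $j$ is orthogonal to $Z_j$. The first two conditions are determined by $\mathcal F$ and the other columns. When they hold, Fourier inversion on a $D$-dimensional subspace of $Z_j$ bounds the conditional probability of the third. This gives
$$\PP(E_j)\le p^{-D}+\exp(-2\epsilon\tau^2n)=p^{-D}+\exp(-2\epsilon n^{2\kappa}).$$

Suppose that $\mathcal R$ and $\mathcal R'$ fail. Apply Lemmas \ref{lem:short} and \ref{lem:long} with $r=0$, and apply Lemma \ref{lem:short} also to the transpose. Outside an event of probability $n^{-1+o(1)}$, every nonzero left null vector of $C$ is spread, and every nonzero right null vector has at least $\eta n$ nonzero coordinates. At most $\eta n/2+1$ indices are not deep, so
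\begin{equation}\label{eq:deep}
\text{each nonzero right null vector is nonzero at $\eta n/3$ or more deep indices.}
\end{equation}
If a right null vector is nonzero at $j$, then column $j$ is in the span of the others, and $Z_j$ is the left null space of $C$. So when the corank is at least $D$, at least $\eta n/3$ of the events $E_j$ occur. Markov's inequality now gives \eqref{eq:corank}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a prime $p$ between $n^{1/2+\kappa}$ and $2n^{1/2+\kappa}$. A singular integer matrix is singular modulo $p$, so \eqref{eq:corank} with $D=1$ proves the second assertion. On $\mathcal R\cup\mathcal R'$ the matrix $M$ is singular. The first assertion therefore follows from Lemma \ref{lem:mainterm}, since $\kappa<1/6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cl}]
Choose $\ell\ge1$ with $p^{\ell-1}\Gamma_p=0$ for all $p\in P$, and let $a=\prod_{p\in P}p^\ell$. The event in question is that $\cok C\otimes\ZZ/a\ZZ\cong\bigoplus_p\Gamma_p$.

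Fix $r$ and take the random set $J$ as before. Let $\mathcal G$ be the event that, for each $p\in P$, the columns outside $J$ are linearly independent modulo $p$ and all relations are spread. By Lemmas \ref{lem:mainterm}, \ref{lem:short} and \ref{lem:long}, the second requirement holds with probability $1-o(1)$. The first fails only if some nonzero right null vector vanishes on $J$. Since $J$ is independent of $M$, \eqref{eq:corank} and \eqref{eq:deep} give, for any $D$,
$$\limsup_{n\to\infty}\PP(\mathcal G^c)\le\sum_{p\in P}\Big(\frac3\eta\,p^{-D}+p^D(1-\eta/3)^r\Big).$$
Thus the left side tends to $0$ as $r\to\infty$.

Condition on $\mathcal F$, on $J$ and on the columns outside $J$, and suppose that $\mathcal G$ holds. The quotient of $(\ZZ/a\ZZ)^n$ by these columns is isomorphic to $(\ZZ/a\ZZ)^r$. The images of the remaining $r$ columns in it are independent.

A nontrivial character of the quotient has the form $v\mapsto\exp(2\pi\sqrt{-1}\,w\cdot v/a)$, where $w\ne0$ is orthogonal modulo $a$ to the columns outside $J$. Some multiple of $w$ has prime order $p$, and so equals $(a/p)w'$ for a relation $w'$ modulo $p$. Since $w'$ is spread, each column $j\in J$ has at least $\epsilon n$ coins in rows where $w_i\ne0$. The expected value of the character on that column therefore has modulus at most $\cos(\pi/a)^{\epsilon n}$.

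Hence the joint law of the $r$ images tends to the uniform law in total variation. Up to an error that vanishes as $n\to\infty$ and then $r\to\infty$, the group $\cok C\otimes\ZZ/a\ZZ$ is distributed as the cokernel of a uniform $r\times r$ matrix over $\ZZ/a\ZZ$.

The $p$-parts of such a matrix are independent, and each is the reduction of a Haar-random matrix over $\ZZ_p$. Friedman and Washington \cite{fw} proved that the cokernel of a Haar-random $r\times r$ matrix over $\ZZ_p$ is isomorphic to $\Gamma_p$ with probability tending to $|\mathrm{Aut}\,\Gamma_p|^{-1}\prod_{i\ge1}(1-p^{-i})$ as $r\to\infty$. This proves the theorem.
\end{proof}

\end{document}
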